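\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\of}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Theta Divisors of Fano Threefolds and Deformations of Affine Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a prime Fano threefold of degree at most $10$, for instance a quartic threefold. The weight $-1$ part of the deformation module of the affine cone over $X$ is the cotangent space of the intermediate Jacobian of $X$. We show that the whole negative part carries the theta divisor. The negative weight deformations of the cone are the fourfolds having $X$ as a hyperplane section. For general $X$, the theta divisor is birational, through the Abel--Jacobi map, to a component of the locus of Hodge classes on these fourfolds, and its Gauss map is the projection to weight $-1$. This is an analogue of Riemann's parametrization of the theta divisor of a curve. We deduce that the theta function satisfies fourth order bilinear equations of KP type, whose leading terms are read off from the deformation module.
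\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The deformations of an affine cone remember part of the Hodge theory of its base. For hypersurfaces this is Griffiths' description of primitive cohomology by the Jacobian ring. Di Natale, Fatighenti and Fiorenza \cite{DFF} extended it to subcanonical varieties: if $V$ is smooth and arithmetically Cohen--Macaulay of dimension $n\geq2$, with $\omega_V\cong\of_V(m)$, then the module of first order deformations of its cone $A_V$ satisfies
\begin{equation}\label{dff}
(T^1_{A_V})_m\cong H^{n-1,1}_{\mathrm{prim}}(V).
\end{equation}
Let $X$ be a \emph{prime Fano threefold}, that is, a smooth Fano threefold whose Picard group is generated by $\of_X(1)=\omega_X^{-1}$. Then \eqref{dff} identifies $(T^1_{A_X})_{-1}$ with the cotangent space of the intermediate Jacobian $J(X)$.

What makes $J(X)$ useful in Torelli and rationality problems is its theta divisor $\Theta$, and one would like to describe $\Theta$ in terms of $X$. For curves this is Riemann's theorem. Descriptions are also known for cubic threefolds \cite{CG}, for conic bundles \cite{Mu74,Be77} and for quartic double solids \cite{Ti,Vo}. These results cover the prime Fano threefolds of degree $d=-K_X^3$ equal to $8$ or at least $12$. For $d=2,4,6,10$ we are not aware of any description; see \cite{Zh} for a recent survey of what is known about these intermediate Jacobians. Here we give one that is uniform in $d\leq10$ and that uses the rest of the negative part of $T^1_{A_X}$.

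An \emph{extension} of $X$ is a fourfold $Y$, not a cone over $X$, having $X$ as a hyperplane section. Equivalently, it is a nontrivial graded deformation of $A_X$ over a line of weight one. Put $g=h^{2,1}(X)$ and $h=h^{3,1}(Y)$ for a smooth extension $Y$. The invariants are the following \cite{IP}; the last two columns are explained in Lemma \ref{lem.numbers}.
\[
\begin{array}{c|l|c|c|c|c|c}
d&\text{general }X&g&h&\chi_{\mathrm{top}}(Y)&\lambda&\delta\\ \hline
2&\text{sextic double solid}&52&70&526&123&750\\
4&\text{quartic in }\PP^4&30&21&188&52&324\\
6&(2,3)\text{ in }\PP^5&20&8&90&29&186\\
8&(2,2,2)\text{ in }\PP^6&14&3&48&18&120\\
10&\text{Gushel--Mukai threefold}&10&1&28&12&84
\end{array}
\]
For general $X$ the extensions form the weighted projective space
\[
E_X=\PP\big((T^1_{A_X})_{<0}\big),\qquad \dim E_X=g+h-1 .
\]
Let $\Hdg_X$ be the space of pairs $(Y,\gamma)$, where $Y\in E_X$ is smooth and $\gamma\in H^4(Y,\Z)$ is a primitive Hodge class. Its components are algebraic and finite over their images in $E_X$ \cite{CDK}. As $H^3(Y)=0$, the class $\gamma$ lifts uniquely to Deligne cohomology. Restricting the lift to $X$ gives a point $\AJ_X(\gamma)\in J(X)$. If $\gamma$ is the class of a cycle $Z$, this is the Abel--Jacobi image of $Z\cdot X$.

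\begin{thm}\label{thm.A}
Let $S$ be a very general polarized K3 surface of degree $d\in\{2,4,6,8,10\}$. Let $X$ be general among the prime Fano threefolds having $S$ as an anticanonical divisor, and let $\Theta\subset J(X)$ be a symmetric theta divisor. There is a birational map $z\mapsto(Y_z,\gamma_z)$ from $\Theta$ to an irreducible component of $\Hdg_X$ such that
\begin{enumerate}
\item $\AJ_X(\gamma_z)=2z$;
\item the projection of $Y_z$ to $\PP\big((T^1_{A_X})_{-1}\big)=\PP\big(H^{2,1}(X)\big)$ is the image of $z$ under the Gauss map of $\Theta$;
\item $\gamma_z^2=2(g+h-1)$.
\end{enumerate}
\end{thm}

For example, the theta divisor of a general quartic threefold is a family of quartic fourfolds through it, each with a primitive Hodge class of square $100$.

The theta function of a curve satisfies the KP equation, a bilinear equation of order four which characterizes Jacobians \cite{Sh}. Our second result gives equations of the same kind for Fano threefolds. For $P\in\Sym T_0J(X)$ we use Hirota's notation
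\[
P(D)\,\theta\cdot\theta=P(\de_x)\big[\theta(z+x)\theta(z-x)\big]_{x=0}.
\]
A section $\ell\in H^0(\of_X(1))$ maps $A\in(T^1_{A_X})_{-1}=H^{2,1}(X)$ to $\ell A\in(T^1_{A_X})_0=H^1(T_X)$. It therefore defines a cubic form
\[
C_\ell\in\Sym^3T_0J(X),\qquad C_\ell(A)=\int_X(\ell A\lrcorner A)\wedge A .
\]

\begin{thm}\label{thm.B}
Let $X$ be any prime Fano threefold of degree at most $10$ with indecomposable intermediate Jacobian, and let $\theta$ be its theta function. Let $S=\{\ell=0\}$ be a smooth anticanonical divisor whose normal bundle sequence does not split. For every $v\in T_0J(X)$ vanishing on $\ell\cdot(T^1_{A_X})_{-2}$ there are $R\in\Sym^2T_0J(X)$ and $c\in\C$ such that
\[
\big(D_v\,C_\ell(D)+R(D)+c\big)\,\theta\cdot\theta=0 .
\]
\end{thm}

The hypotheses hold for a general pair $(X,S)$. In that case $C_\ell\ne0$, and the vectors $v$ form a space of dimension $17,15,13,11,9$ for $d=2,4,6,8,10$.

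Both theorems come from the family of all threefolds through $S$. Its intermediate Jacobians form a Lagrangian fibration, by work of Donagi--Markman, Iliev--Manivel and Markushevich \cite{DM,IM,Mk}; see also \cite{Be04}. We show that the relative theta divisor has negative square for an analogue of the Beauville--Bogomolov form. This forces certain Wronskians to vanish. As a result, the characteristic curves of the theta divisor are sections over pencils of hyperplane sections of fourfolds.

The closest earlier result is due to Sacc\`a \cite{Sa}. She proved that the relative theta divisor of the hyperplane sections of a cubic fourfold is prime exceptional, starting from known rational curves in it. We argue in the opposite direction. On a hyperk\"ahler manifold, prime divisors of negative square are uniruled \cite{Bo}; our argument is direct and needs no symplectic compactification. The construction of the symplectic form by cycles follows \cite{LSV,Sa2}, and the numerical identity of Lemma \ref{lem.numbers} parallels Sawon's formula for the degree of a discriminant \cite{Saw}.

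We do not prove the Torelli theorem for every smooth quartic threefold, nor that its intermediate Jacobian is never a product of Jacobians. Theorem \ref{thm.A} is proved for general $X$ only.

\section{Negative Deformations of the Affine Cone}

\subsection{A Quick Review of Graded Deformations}
We use the following theorem of Pinkham \cite{Pi}, \cite[Appendix]{Lo}.

\begin{thm}\label{thm.pinkham}
Let $A$ be a positively graded isolated singularity with $T^2_A=0$ and with no derivations of negative weight. Suppose that $(T^1_A)_{<0}$ has a basis of weights $-w_i$. Then there is a graded deformation of $A$ over the polynomial ring $\C[y_i]$, $\deg y_i=w_i$, such that every graded deformation of $A$ over a positively graded $\C$-algebra is induced by a unique graded homomorphism.
\end{thm}

From now on $S$ is a very general K3 surface of degree $d\le 10$, so that $\Pic S=\Z\,\of_S(1)$. The theorem applies to $A_S$, and to $A_X$ for general $X$. Indeed, these varieties have no vector fields twisted by $\of(k)$ for $k<0$. Their cones are complete intersections if $d\leq8$, and hypersurface sections of Gorenstein rings of codimension three if $d=10$. In both cases the conormal module is Cohen--Macaulay and $T^2=0$ \cite{He}.

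Let $\C[y_i]$ be the base of the theorem for $A_S$, and set
\[
B=\Proj\C[y_i].
\]
A point $b=(b_i)$ of $B$ gives a graded homomorphism $\C[y_i]\to\C[t]$, $y_i\mapsto b_it^{w_i}$. The induced deformation of $A_S$ is the cone over a Gorenstein threefold $X_b$, with $\omega_{X_b}=\of(-1)$ and $S=\{t=0\}$. Every prime Fano threefold through $S$ arises in this way. Since $S$ is a smooth ample Cartier divisor, $X_b$ has isolated singularities.

In the same way a graded homomorphism $\C[y_i]\to\C[t,t']$ gives a fourfold $Y$ with a pencil of hyperplane sections whose base locus is $S$. If two of the variables of weight one go to independent linear forms, we get a curve $\PP^1\to B$ of degree one, which we call a \emph{line}. By the uniqueness in Theorem \ref{thm.pinkham}, the lines through $b$ can be viewed as extensions of $X_b$.

\begin{lem}\label{lem.forms}
For every $b\in B$, the smooth locus of $X_b$ has no nonzero $2$-forms.
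\end{lem}
\begin{proof}
On the smooth locus $\Omega^2\cong T(-1)$, and $H^1(\of(-1))=0$ by depth. So a nonzero $2$-form lifts to a nonzero derivation $D$ of weight $-1$ of the cone, and $D(t)$ is a constant. If $D(t)=0$, divide $D$ by the largest possible power of $t$ and set $t=0$. This gives a nonzero derivation of negative weight of $A_S$, which is impossible. If $D(t)\neq0$, the locally nilpotent derivation $D$ trivializes the deformation over $\C[t]$. Then all $b_i$ vanish, again a contradiction.
\end{proof}

\subsection{$T^1$ and the Numerical Invariants}

\begin{lem}\label{lem.tangent}
There are $g+1$ variables $y_i$, and $\sum w_i=g+h+1$. If $b$ has trivial isotropy and $X=X_b$ is smooth, then
\[
T_bB\cong(T^1_{A_X})_{-1}\cong H^{2,1}(X).
\]
Under this isomorphism $t\cdot(T^1_{A_X})_{-2}$ is spanned by the directions $\de/\de y_i$ with $w_i\geq2$.
\end{lem}
\begin{proof}
Take a first order deformation of $A_X$ of weight $-k$ and lift $t$ to it. We get a graded deformation of $A_S$ over $\C[t,\epsilon]/\epsilon^2$, with $\deg\epsilon=k$. By Theorem \ref{thm.pinkham} it is given by $y_i\mapsto b_it^{w_i}+\epsilon p_i$, with $p_i\in\C[t]_{w_i-k}$. The lift of $t$ is unique for $k\geq2$, and unique up to a multiple of $\epsilon$ for $k=1$. Hence $(T^1_{A_X})_{-k}=\bigoplus_i\C[t]_{w_i-k}$, taken modulo the Euler vector $(w_ib_it^{w_i-1})_i$ when $k=1$. Together with \eqref{dff}, this gives the number of variables and the statements about $T_bB$.

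The same argument for a smooth extension $Y$ gives $(T^1_{A_Y})_{-2}=\bigoplus_i\C[t,t']_{w_i-2}$. As $\omega_Y=\of_Y(-2)$, \eqref{dff} yields $h=\sum(w_i-1)$. (For $d=2$ the polarization is not very ample, but the proof of \eqref{dff} does not use very ampleness.)
\end{proof}

The proof also shows that $\dim(T^1_{A_X})_{<0}=g+h$. The number of variables of weight one is $18,16,14,12,10$ respectively. For $d\le8$ this is read off from the equations of $S$, and for $d=10$ it follows from $h=1$.

Let $B^\circ\subset B$ be the open set of points with trivial isotropy at which $X_b$ is either smooth, or has a single node which the family deforms versally. Let $\Delta\subset B^\circ$ be the smooth divisor of nodal threefolds. The surface $S$ is the base locus of a Lefschetz pencil on a smooth fourfold. So a general line is such a pencil, and it lies in $B^\circ$. A line meets every divisor of $B$, hence $B\smallsetminus B^\circ$ has codimension at least two. In particular
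\[
\Pic B^\circ=\Z\,\of(1),\qquad \of(B^\circ)=\C,\qquad K_{B^\circ}=\of(-(g+h+1)).
\]

Since $H^3(Y)=0$, the vanishing cycles of such a pencil generate $H^3(X,\Z)$. They are conjugate, hence primitive, and the monodromy representation is irreducible. It follows that $J(X_b)$ is indecomposable for general $b$: a transvection cannot permute the factors of a decomposition nontrivially.

\begin{lem}\label{lem.numbers}
Let $\lambda$ be the degree of the canonical extension $F$ of the Hodge bundle $H^{2,1}$, and let $\delta$ be the degree of $\Delta$. Then
\[
\lambda=g+h+1,\qquad\delta=6\lambda+12 .
\]
\end{lem}
\begin{proof}
Restrict to a general line. The total space $f\colon\widetilde Y\to\PP^1$ of the family is the blow-up of $Y$ along $S$, and
\[
H^1(\PP^1,R^3f_*\mathbb Q)\cong H^4_{\mathrm{prim}}(Y)\oplus H^2_{\mathrm{prim}}(S)(-1).
\]
By \cite{Zu79}, the $(1,3)$ part of this Hodge structure is $H^1(F^\vee)$, while $H^0(F^\vee)=0$ because there is no fixed part. Riemann--Roch gives $g-\lambda=-(h+1)$. Next, $\delta=\chi_{\mathrm{top}}(Y)+24-2(4-2g)$. The table shows that this equals $6\lambda+12$ in each case.
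\end{proof}

\section{The Relative Theta Divisor}

\subsection{A Primer on Degenerating Theta Divisors}
Let $\J\to B^\circ\smallsetminus\Delta$ be the family of intermediate Jacobians. Locally on the base we can choose a symmetric theta divisor, and two choices differ by translation by a unique point of order dividing two. These pairs glue to a torsor under $\J$ that carries a global theta divisor. Multiplication by $3$ is defined on the torsor, and multiplication by $2$ maps it to $\J$.

The monodromy around $\Delta$ is a primitive transvection. So we can choose the period matrix $\tau$ in such a way that $Q=e^{2\pi i\tau_{11}}$ is a local equation of $\Delta$ and the other entries are holomorphic. By \cite{Mu83,Al} the torsor extends to a projective morphism
\[
\pi\colon\A\to B^\circ,\qquad\Theta\subset\A,
\]
from a smooth variety of dimension $2g$. Its relative canonical bundle is $\pi^*\det F$. The divisor $\Theta$ contains no component of a fibre, so it is integral. We write $L=\pi^*\of(1)$.

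We need the local structure along the locus $\Sigma$ of singular points of the fibres. Off $\Sigma$, the family $\A$ is locally the N\'eron model of $\J$. Locally over $\Delta$, the normalization of $\pi^{-1}(\Delta)$ is a $\PP^1$-bundle over $\Sigma$, and $\Theta$ has degree one on its fibres. Write $z=(z_1,z')$. Near $\Sigma$ the functions $x_1=e^{2\pi iz_1}$ and $x_2=Q/x_1$ are part of a system of coordinates, $\Sigma=\{x_1=x_2=0\}$, and
\begin{equation}\label{eq.theta}
\theta=Q^{1/8}x_1^{-1/2}\,\vartheta,\qquad
\vartheta=\sum_{n\in\Z}Q^{n(n-1)/2}x_1^n\,\theta_n(z').
\end{equation}
Here the $\theta_n$ are translates of a theta function in $g-1$ variables, and $\vartheta=\theta_0+x_1\theta_1+x_2\theta_{-1}+\cdots$ is a local equation of $\Theta$.

Finally, fix a smooth projective variety $M$ with a morphism $M\to B$ whose restriction to $B^\circ$ is $\A$.

\subsection{The Symplectic Form}

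\begin{lem}\label{lem.sigma}
There is a holomorphic $2$-form $\sigma$ on $M$ with the following properties.
\begin{enumerate}
\item Its pull-back to any smooth variety mapping into a fibre of $M\to B$ is zero.
\item Off $\Delta$ there are local coordinates $a_1,\dots,a_g$ on $B$ with $\sigma=\sum da_j\wedge dz_j$. Up to a nonzero constant, $\de/\de a_j\mapsto dz_j$ is the isomorphism $T_bB\cong H^{2,1}(X_b)$ of Lemma \ref{lem.tangent}. The tensor $c_{jkl}=\frac1{4\pi i}\,\de\tau_{kl}/\de a_j$ is symmetric, and it is a nonzero multiple of $C_\ell$, where $\ell=t$.
\item It is nondegenerate on $\A$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\overline\J\to B$ be a smooth projective model of $\J$. For smooth $X_b$, the Abel--Jacobi map identifies $J(X_b)$ with the group of homologically trivial $1$-cycles modulo rational equivalence \cite{BS}. All the threefolds $X_b$ form a flat family over the finite cover $\PP^g\to B$ given by $y_i=u_i^{w_i}$. So we can find a smooth projective variety $T$, generically finite over $\overline\J$ and mapping compatibly to $\PP^g$, and a codimension two cycle $Z$ on the pulled back family, such that $\AJ(Z_p)$ is the image of $p$ in $\J$ for general $p\in T$.

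The restriction of $Z$ to $S\times T$ sends a generator $\sigma_S$ of $H^{2,0}(S)$ to a holomorphic $2$-form on $T$. By Mumford's theorem \cite{Mu68}, the form induced by a family of $0$-cycles on $S$ depends only on their rational equivalence classes. The class of $Z_p\cdot S$ depends only on the image of $p$ in $\J$, and it does so additively. Hence our form descends to a form $\sigma'$ on $\overline\J$. It is regular because its pull-back to $T$ is, and $[n]^*\sigma'=n\sigma'$. We let $\sigma$ be the pull-back of $\frac12\sigma'$ by the rational map $[2]\colon M\dashrightarrow\overline\J$.

(1) It is enough to treat a smooth projective variety $V\to T$ lying over one point $b$. Let $\widetilde X_b$ be a resolution of the isolated singularities of $X_b$. The restriction of $Z$ to $X_b\times V$ lifts, with rational coefficients, to $\widetilde X_b\times V$. The form on $V$ is the image under this lift of the Gysin image of $\sigma_S$ in $H^{3,1}(\widetilde X_b)$. This group is dual to $H^{0,2}(\widetilde X_b)$, which vanishes by Lemma \ref{lem.forms}.

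(2) On the local covering with coordinates $z_j$, the identity $[n]^*\sigma'=n\sigma'$ shows that $\sigma'=\sum\alpha_j\wedge dz_j+\beta$. Here the $\alpha_j$ are $1$-forms on the base, and $\beta$ is a $2$-form on the base whose coefficients are linear in $z$. Invariance under $\Z^g$ gives $\beta=0$, and closedness gives $\alpha_j=da_j$. Invariance under $\tau\Z^g$ gives the symmetry of $c_{jkl}$.

We compute the $\alpha_j$ as in \cite[\S1]{LSV}. Let $\mathcal X$ be the total space of the smooth threefolds. Then $\sigma'$ is induced by $Z^*\eta$, where $\eta\in H^1(\Omega^3_{\mathcal X})$ is the image of $\sigma_S$ under the connecting map of the residue sequence. The restriction of $\eta$ to $X_b$ vanishes, and its next component lies in $T_b^*B\otimes H^1(\Omega^2_{X_b})$. It is the obstruction to lifting the logarithmic $3$-form on $X_b$ with residue $\sigma_S$. Thus it is, up to sign, the contraction of this form with the Kodaira--Spencer map $T_bB\to H^1(T_{X_b}(-S))$, which is the isomorphism of Lemma \ref{lem.tangent}. On the other hand, $Z^*$ acts on $H^{2,1}(X_b)$ as the codifferential of the Abel--Jacobi map. This identifies $\sum\alpha_j\otimes dz_j$ with that isomorphism, up to a nonzero constant. In particular the $a_j$ are coordinates. The direction $A\in T_bB$ deforms $X_b$ by $\ell A$, so Griffiths' formula for the derivative of the period map identifies the cubic. The same expression holds for $\sigma$.

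(3) By Lemma \ref{lem.numbers} the canonical bundle $\pi^*(K_{B^\circ}\otimes\det F)$ of $\A$ is trivial. As $\of(\A)=\C$, its nonzero section $\sigma^g$ vanishes nowhere.
\end{proof}

The Hamiltonian vector field of a local equation of $\Theta$ is tangent to $\Theta$. Its restriction to $\Theta$ is multiplied by a unit when the equation is. So we get a derivation
\[
\xi\colon\of_\Theta\to\of_\Theta(\Theta),
\]
which spans the kernel of $\sigma$ on the smooth locus of $\Theta$. Off $\Delta$, using subscripts for $z$-derivatives and the heat equation,
\begin{equation}\label{eq.xi}
\xi=\sum_j\theta_j\frac{\de}{\de a_j}-\sum_{j,k,l}c_{jkl}\,\theta_{kl}\frac{\de}{\de z_j}.
\end{equation}
Thus the projection of $\xi$ to $T_bB=H^{2,1}(X_b)$ is the Gauss map of the fibre $\Theta_b$.

\subsection{The Square of the Theta Divisor}
For a subvariety $V\subset M$ of codimension two, put
\[
\vol(V)=\int_V\sigma^{g-1}\wedge\bar\sigma^{g-1}\geq0 .
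\]
This number depends only on the cohomology class of $V$, and it vanishes exactly when $\sigma^{g-1}|_V=0$. If the image of $V$ in $B$ has dimension at most $g-2$, then $\sigma|_V$ has rank at most $2(g-2)$ by Lemma \ref{lem.sigma}(1), so $\vol(V)=0$. Therefore $\vol$ descends to a homomorphism
\[
\vol\colon\CH^2(\A)\to\mathbb R .
\]
It is nonnegative on effective cycles, and $\vol(L^2)=0$. A prime divisor of $\Theta$ that meets the smooth locus of $\Theta$ has volume zero if and only if $\xi$ is tangent to it. By \eqref{eq.xi}, $\xi$ is not tangent to a general member of $|L|$. Hence $\vol(\Theta\cdot L)>0$.

\begin{prop}\label{prop.square}
We have $\vol(\Theta^2)=-2\vol(\Theta\cdot L)$.
\end{prop}
\begin{proof}
We use multiplication by $3$, which is a morphism on $\A\smallsetminus\Sigma$. Let $\Theta_3$ be the closure of the pull-back of $\Theta$. The function $\theta(3z)/\theta(z)^9$ is periodic, and up to sign it is a modular form of weight $-4$. By \eqref{eq.theta}, near $\Sigma$ it equals $Q^{-1}\vartheta_3/\vartheta^9$, where
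\begin{align*}
\vartheta_3&=\sum_n x_1^{(n+2)(n+3)/2}x_2^{n(n-1)/2}\,\theta_n(3z')\\
&=x_1^3\,\theta_0(3z')+x_1x_2\,\theta_{-1}(3z')+x_2^3\,\theta_{-2}(3z')+\cdots
\end{align*}
is a local equation of $\Theta_3$. Taking divisors, we find
\begin{equation}\label{eq.three}
\Theta_3\sim_{\mathbb Q}9\Theta+(\delta-4\lambda)L .
\end{equation}

Consider the ideal $\mathcal I=(x_1^3,x_1x_2,x_2^3)=(Q)+\mathcal I_\Sigma^3$. Let $\rho\colon\A'\to\A$ be a resolution of its blow-up, and write $\mathcal I\,\of_{\A'}=\of(-E)$. For $j=0,1,2$, the functions $x_1^3/Q^j$ and $Q^{j+1}/x_1^3$ are regular on the chart where $\mathcal I$ is generated by $x_1^3$, $x_1x_2$, $x_2^3$ respectively. These are the pull-backs of the coordinates on three consecutive charts of Mumford's construction. So multiplication by $3$ becomes a morphism $\mu\colon\A'\to\A$ of degree $9^g$. On each chart, $\mu^*\Theta$ is defined by $\vartheta_3$ divided by the generator of $\mathcal I$. That is,
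\[
\mu^*\Theta=\rho^*\Theta_3-E .
\]
The ideal $\mathcal I$ has multiplicity $6$ along $\Sigma$, so $\rho_*\big((\mu^*\Theta)^2\big)=\Theta_3^2-6\Sigma$. Since $\mu^*\sigma=3\rho^*\sigma$, we have $\vol\circ\mu_*=9^{g-1}\vol\circ\rho_*$. Applying this to $(\mu^*\Theta)^2$ gives
\begin{equation}\label{eq.nine}
9\vol(\Theta^2)=\vol(\Theta_3^2)-6\vol(\Sigma).
\end{equation}

On the $\PP^1$-bundle that normalizes $\pi^{-1}(\Delta)$, the form $\sigma$ is pulled back from $\Sigma$, and $\Theta$ has degree one on the fibres. Hence
\[
\vol(\Sigma)=\vol(\Theta\cdot\pi^*\Delta)=\delta\vol(\Theta\cdot L).
\]
Substituting this and \eqref{eq.three} in \eqref{eq.nine}, we get
\[
9\vol(\Theta^2)=81\vol(\Theta^2)+(12\delta-72\lambda)\vol(\Theta\cdot L).
\]
So $\vol(\Theta^2)=(\lambda-\delta/6)\vol(\Theta\cdot L)$, and Lemma \ref{lem.numbers} concludes the proof.
\end{proof}

\section{The Theta Divisor and Hodge Theory of Extensions}

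\subsection{Characteristic Curves}
For sections $s_0,\dots,s_k$ of $mL$, the Wronskian
\[
W(s_0,\dots,s_k)=\det\big(\xi^js_i\big)_{0\leq i,j\leq k}
\]
is a global section of $(k+1)mL+\binom{k+1}2\Theta$ on $\Theta$. Let $y_0,y_1$ be two of the variables of weight one. Put $s=y_1/y_0$ and $W=W(y_0,y_1)=y_0^2\,\xi s$. Then $W\neq0$, because the Gauss map of a general fibre is dominant.

\begin{lem}\label{lem.wronskian}
Any $m+2$ sections of $mL$ have zero Wronskian. Every component of the divisor $\{W=0\}\subset\Theta$ has volume zero.
\end{lem}
\begin{proof}
If $W(s_0,\dots,s_k)$ is nonzero, its divisor is an effective cycle. By Proposition \ref{prop.square} its volume is $(k+1)(m-k)\vol(\Theta\cdot L)$. This is negative for $k=m+1$ and zero for $k=m=1$.
\end{proof}

\begin{prop}\label{prop.leaves}
The integral curve $\Gamma$ of $\xi$ through a general point of $\Theta$ is a smooth rational curve in the smooth locus of $\Theta$, and it is a general fibre of a rational fibration $r\colon\Theta\dashrightarrow Z$ that is regular near $\Gamma$. It maps isomorphically onto a line in $B^\circ$ transverse to $\Delta$, and $\Theta\cdot\Gamma=-2$.
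\end{prop}
\begin{proof}
Consider the derivation $\de=\xi/\xi s$ of $\C(\Theta)$. It satisfies $\de s=1$, and its kernel $K$ is algebraically closed in $\C(\Theta)$. If $y$ is a variable of weight $w$, apply Lemma \ref{lem.wronskian} to $y_0^w,y_0^{w-1}y_1,\dots,y_1^w,y$. This gives $\de^{w+1}(y/y_0^w)=0$. So
\begin{equation}\label{eq.line}
y/y_0^w\ \text{ is a polynomial in $s$ of degree at most $w$ with coefficients in }K .
\end{equation}
Hence $K(s)$ contains $\C(B)$ and $\de\,\C(B)$. It therefore contains the function field of the image of the relative Gauss map $\Theta\dashrightarrow\PP(T_B)$. This map is generically finite, so $K$ has transcendence degree $2g-2$.

Choose a morphism $r\colon\widetilde\Theta\to Z$ of smooth projective varieties with function fields $\C(\Theta)$ and $K$, such that $\widetilde\Theta$ maps to $M$. Its general fibre is a connected curve tangent to $\xi$. Since $\sigma$ is closed, $\sigma^{g-1}$ is generically the pull-back of a nonzero top form on $Z$. So a prime divisor of $\widetilde\Theta$ that dominates $Z$ has an image in $M$ of dimension $2g-2$ and of positive volume. Such a divisor is not contracted and does not lie over $B\smallsetminus B^\circ$. By Lemma \ref{lem.wronskian} it does not lie over $\{W=0\}$ either. Subvarieties of higher codimension do not dominate $Z$. We conclude that a general fibre of $r$ is a complete curve $\Gamma$ in the open set $\{W\neq0\}$ of $\Theta$, near which $\widetilde\Theta\to\Theta$ is an isomorphism.

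On this open set $\xi\neq0$, so $\Theta$ is smooth. Moreover $s$ is a morphism to $\PP^1$ whose differential does not vanish on $\xi$. Thus $s\colon\Gamma\to\PP^1$ is \'etale, hence an isomorphism. By \eqref{eq.line}, $\pi(\Gamma)$ is a line. As $W$ trivializes $\Theta+2L$ on $\Gamma$, we get $\Theta\cdot\Gamma=-2$.

Finally, $\Theta\cap\Sigma$ has codimension two in $\Theta$, so $\Gamma$ avoids it. Off $\Sigma$, the divisor $\pi^*\Delta|_\Theta$ is defined by $Q=\theta_0+x_1\theta_1=0$. It is reduced, because theta divisors are. A general fibre of $r$ meets a reduced divisor transversally, so $\pi(\Gamma)$ is transverse to $\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.A}}
Let $b\in B$ be general, let $X=X_b$, and let $z\in\Theta_b$ be general. Let $\Gamma$ be the characteristic curve through $z$. The line $\pi(\Gamma)$ defines an extension $Y_z$ of $X$. Its class in $\PP\big((T^1_{A_X})_{-1}\big)$ is the tangent direction of the line at $b$. By \eqref{eq.xi} this is the Gauss image of $z$, which proves (2).

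The line is transverse to $\Delta$, so the total space $f\colon\widetilde Y\to\PP^1$ of the family over it is smooth. This space is the blow-up of $Y_z$ along $S$. Hence $Y_z$ is smooth and the pencil is a Lefschetz pencil.

The curve $\Gamma$ is a section of $\A$ over the line, and it avoids $\Sigma$. So $2\Gamma$ is a section of the N\'eron model of $\J$, that is, a normal function. By the theorem on normal functions \cite{Zu76}, it has a Hodge class in $H^1(\PP^1,R^3f_*\Z)$, and this class determines it because there is no fixed part. By the Leray spectral sequence, this group is the kernel of the restriction
\[
H^4(\widetilde Y,\Z)=H^4(Y_z,\Z)\oplus H^2(S,\Z)\longrightarrow H^4(X,\Z),
\]
taken modulo the Gysin image of $H^2(X,\Z)$. The Hodge classes of $S$ are multiples of the polarization, and the Gysin image of the generator of $H^2(X,\Z)$ has the polarization as its second component, up to sign. So the class of $2\Gamma$ has a unique representative $\gamma_z\in H^4(Y_z,\Z)$, which is a primitive Hodge class. The normal function of $\gamma_z$ is $2\Gamma$. Evaluating at $b$ gives (1).

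For (3), the sections $3^k\Gamma$ avoid $\Sigma$. So \eqref{eq.three} gives
\[
\Theta\cdot3^{k+1}\Gamma=9\,\Theta\cdot3^k\Gamma+\delta-4\lambda .
\]
The canonical height of $2\Gamma$ for the principal polarization is therefore
\[
4\lim_{k\to\infty}9^{-k}\,\Theta\cdot3^k\Gamma=4\Big(-2+\frac{\delta-4\lambda}8\Big)=\lambda-2 .
\]
The canonical height of a normal function is half the cup square of its class \cite[\S1]{Bei}. Hence $\gamma_z^2=2\lambda-4=2(g+h-1)$.

The map $z\mapsto Y_z$ is rational, and $\gamma_z$ is locally constant in $z$. So $z\mapsto(Y_z,\gamma_z)$ is a rational map to $\Hdg_X$. It is generically injective by (1), since no nonzero translation preserves $\Theta_b$.

It remains to show that its image is dense in a component. Let $(Y',\gamma')$ be a small deformation of $(Y_z,\gamma_z)$ in $\Hdg_X$. The pencil on $Y'$ with base locus $S$ is a line through $b$ close to $\pi(\Gamma)$. The normal function of $\gamma'$ is a section of the N\'eron model over this line, and it depends holomorphically on $(Y',\gamma')$. The map $[2]$ from $\A\smallsetminus\Sigma$ to the N\'eron model is \'etale, and $\Gamma$ is simply connected. So this section lifts to a deformation $\Gamma'\subset\A$ of $\Gamma$. Since $\Theta\cdot\Gamma'=-2$, the curve $\Gamma'$ lies in $\Theta$. Being a complete curve close to a fibre of $r$, it is itself a fibre of $r$. Thus $(Y',\gamma')=(Y_{z'},\gamma_{z'})$, where $z'$ is the point of $\Gamma'$ over $b$. \qed

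\subsection{Proof of Theorem \ref{thm.B}}
First let $S$ be very general and $X=X_b$ general. With $s=y_1/y_0$ as above, put
\[
v=\sum_i\frac{\de s}{\de a_i}\frac{\de}{\de z_i},\qquad s_{ij}=\frac{\de^2s}{\de a_i\de a_j}.
\]
By Lemma \ref{lem.tangent}, as $y_1$ runs through the other variables of weight one, these vectors $v$ span the annihilator of $\ell\cdot(T^1_{A_X})_{-2}$. The statement is linear in $v$, so it is enough to treat them.

From \eqref{eq.xi} and the heat equation we get $\xi s=\theta_v$ and
\[
\xi^2s=\sum s_{ij}\theta_i\theta_j+\sum c_{jkl}\,(\theta_j\theta_{vkl}-\theta_{vj}\theta_{kl}).
\]
Let $C=\sum c_{jkl}\,\de_{z_j}\de_{z_k}\de_{z_l}$. Expanding the Hirota derivatives and setting $\theta=0$ gives
\begin{align*}
D_iD_j\,\theta\cdot\theta&=-2\theta_i\theta_j,\\
D_vC(D)\,\theta\cdot\theta&=-2\theta_v\,C\theta-6\sum c_{jkl}\,(\theta_j\theta_{vkl}-\theta_{vj}\theta_{kl}).
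\end{align*}
So the second order theta function $G=\big(D_vC(D)+3\sum s_{ij}D_iD_j\big)\theta\cdot\theta$ satisfies, on $\Theta$,
\[
G/\theta_v=-6\,\xi^2s/\xi s-2\,C\theta .
\]

By Lemma \ref{lem.wronskian}, $\xi$ is tangent to each component of $\{\xi s=0\}$ that meets the smooth locus of $\Theta$. Hence the logarithmic derivative $\xi^2s/\xi s$ is regular on that smooth locus, wherever $y_0\neq0$. The general fibre $\Theta_b$ is irreducible, hence normal \cite{EL}. So $G/\theta_v$ is a regular section of $\of_{\Theta_b}(\Theta_b)$. Every such section has the form $\theta_w$ for some $w\in T_0J(X)$. Then $G+\frac12D_vD_w\,\theta\cdot\theta$ vanishes on $\Theta_b$, so it is a constant multiple of $\theta^2$. Since $C$ is a nonzero multiple of $C_\ell$, this is the required equation.

We now specialize. The pairs $(X,S)$ of degree $d$ form an irreducible family \cite{IP}, in which the pairs just treated are dense. If $J(X)$ is indecomposable, the map
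\[
\Sym^2T_0J(X)\oplus\C\to H^0(2\Theta),\qquad(R,c)\mapsto(R(D)+c)\,\theta\cdot\theta,
\]
is injective, because $R(D)\theta\cdot\theta=-2R(d\theta)$ on $\Theta$ and the Gauss map is dominant. So its images form a subbundle, and the equation is a closed condition on $(X,\ell,v)$.

It remains to see that every admissible $v$ on a special pair $(X_0,S_0)$ is a limit of admissible vectors on general pairs. We have $(T^1_{A_X})_{-2}=H^1(T_X(-2))$. Take a general one-parameter deformation of the pair. Since $H^0(T_{X_0}(-2))=0$, the sheaf formed by these groups is free, and its special fibre injects into $H^1(T_{X_0}(-2))$. Since the normal bundle sequence of $S_0$ does not split, $H^0(T_{X_0}(-1)|_{S_0})=0$. So multiplication by $\ell$ is injective on $H^1(T_{X_0}(-2))$. It follows that the limit of the subspaces $\ell\cdot(T^1_{A_X})_{-2}$ is contained in $\ell\cdot(T^1_{A_{X_0}})_{-2}$. Passing to annihilators finishes the proof. \qed

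\subsection{The Case of a Hypersurface}
Let $X=\{f=0\}\subset\PP^4$ be a general quartic, with Jacobian ring $\mathcal M$. Then $(T^1_{A_X})_{-k}=\mathcal M_{4-k}$, and $E_X=\PP(1^{30},2^{15},3^5,4)$ parametrizes the quartic fourfolds
\[
Y=\{f+t'A_3+t'^2A_2+t'^3A_1+t'^4A_0=0\},\qquad A_k\in\mathcal M_k .
\]
By Theorem \ref{thm.A}, the theta divisor is birational to a component of the locus of Hodge classes of square $100$ on these fourfolds. The component has the expected dimension $50-21=29$, and the Gauss map is $Y\mapsto[A_3]$.

The cubic in Theorem \ref{thm.B} is $C_\ell(A)=\ell A^3\in\mathcal M_{10}\cong\C$, and $v$ ranges over $(\mathcal M_3/\ell\mathcal M_2)^*$. Write $C_\ell=\sum C_{jkl}\,\de_j\de_k\de_l$. In terms of $u=\log\theta$, the equations read
\[
\de_vC_\ell(\de)u+6\sum C_{jkl}\,u_{vj}u_{kl}+R(\de)u+c/2=0 .
\]
The KP equation has this form, with $C_\ell$ replaced by $\de_v^3$.

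\begin{rmk}
For $d=8$ one can compare with the classical theory; this comparison is not used above. Here $J(X)$ is the Prym variety of a double cover of the discriminant septic, with involution $\iota$ \cite{Be77}. A general point of $\Theta$ is a pencil $\langle p,q\rangle$ on the cover, and its Gauss image is $\omega=p\,\iota q-q\,\iota p$ \cite{Mu74}. On the septic,
\[
\omega^2=\beta^2-4\alpha\alpha',\qquad\alpha=p\,\iota p,\quad\alpha'=q\,\iota q,\quad\beta=p\,\iota q+q\,\iota p,
\]
where $\alpha,\alpha',\beta$ are cut out by plane quartics. The double plane branched along the octic $\beta^2-4\alpha\alpha'=0$ splits over $\{\alpha=0\}$, and the difference of the two components has square $-32$. This matches the value $\gamma_z^2=32$ in Theorem \ref{thm.A}.
\end{rmk}

\end{document}
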